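\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{On the Persistence of Mean-Field Symmetry Breaking for General
Quantum Lattice Systems with Summable Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
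We prove an infrared bound for all translation-invariant KMS states of
lattice fermions or quantum spins whose interaction is the sum of an
arbitrary short-range part and of a summable attraction decaying like
$|x|^{-d-\sigma}$. No reflection positivity, sign condition or smallness is
needed, and the dimension and temperature are arbitrary. The bound holds for
every $\sigma\in(0,1)$ if the short-range part is invariant under lattice
reflections, and for small $\sigma$ without any symmetry. No such uniform
bound exists for $\sigma>1$. As a consequence, the pure phases of the
corresponding Kac models converge to solutions of the mean-field gap
equation, and symmetries broken in mean field, continuous and non-abelian
ones included, are already broken at a nonzero Kac parameter. This gives
$s$- and $d$-wave superconductivity and itinerant ferromagnetism for Hubbard
models with such an attraction. It also gives spontaneous magnetization,
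stable under perturbations, for the quantum Heisenberg ferromagnet with
couplings $|x|^{-d-\sigma}$ in every dimension.\bigskip

\noindent\textbf{Keywords:} Infrared bound, Kac limit, mean-field, KMS,
continuous symmetry breaking.\bigskip

\noindent\textbf{AMS Subject Classification:} 82B10, 82B20, 82B26, 46N55
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

For a quantum lattice system with summable interactions, the
translation-invariant KMS states are the minimizers of the free energy
density \cite{Araki,AM}. Mean-field interactions are not summable and, in
general, generate no dynamics on the algebra of observables. Bru and de
Siqueira Pedra \cite{BP} described their equilibrium states by gap
equations. For purely attractive models, among others, Bru, de Siqueira Pedra
and Yamaguti Miada \cite{BPY} then showed that these states satisfy the KMS
condition phase by phase, with a dynamics that depends on the phase. This
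theory produces superconducting and magnetic phases on top of an arbitrary
short-range interaction. It does not say whether such phases also occur for
a summable interaction, as distinct KMS states of a \emph{single} dynamics.
This is the question addressed here.

The natural bridge is the Kac limit, in which a summable attraction is spread
over a distance $\gamma^{-1}\to\infty$. The free energy converges to its
mean-field value by the theorems of Lebowitz and Penrose \cite{LP} and Lieb
\cite{Lieb}. Bru, de Siqueira Pedra and Rodrigues Alves \cite{BPR} proved
that equilibrium states accumulate at mean-field ones, for general quantum
lattice systems. As they point out, this does not imply a phase transition
at any $\gamma>0$.

For classical Ising spins and some classical fluids, the transition is known
to survive at $\gamma>0$ \cite{CP,BZ,LMP}. Continuous symmetries are harder.
The main tool for them is the infrared bound of Fr\"{o}hlich, Simon and
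Spencer \cite{FSS}, extended to quantum spins in \cite{DLS} and to
long-range couplings in \cite{FILS}. Biskup, Chayes and Crawford \cite{BCC}
deduced from it that the pure phases of classical spin models with spread-out
couplings lie near the mean-field minimizers. Theirs is the result closest to
the present one. These infrared bounds require reflection positivity, which
holds for special fermionic hopping terms \cite{Koma}, but not for a general
band and filling, nor for the quantum ferromagnet.

The other routes to long-range order also depend on the structure of the
model. They include correlation inequalities \cite{Dyson,KP}, the Nishimori
line \cite{GS} and a multiscale expansion for classical spins \cite{Balaban}.
The recent proofs of magnetization in the nearest-neighbor quantum Heisenberg
ferromagnet for $d\geq3$ and of condensation in the dilute hard-sphere gas
\cite{OA1,OA2} likewise concern specific models. The only general result of
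which we are aware is Israel's \cite{Israel}. By a convexity argument, it
produces order for \emph{some} summable pair interaction, which is not
explicit.

We now describe our results. Let $\Phi$ be a translation-invariant
interaction on $\Z^{d}$, $d\geq1$, for instance any interaction of finite
range. Let $b=(b^{1},\ldots,b^{N})$ be a family of local observables, the
order parameter, with translates $b_{x}$ and space averages
$\overline{b}_{L}$. Consider the local Hamiltonians
\begin{equation}
U_{\Lambda}^{\Phi}-\sum_{x,y\in\Lambda}J(x-y)\,b_{x}\cdot b_{y}\ .
\label{model}
\end{equation}
The basic example is the Kac potential
\begin{equation}
J_{\gamma}(x)\doteq\lambda c_{\sigma}\gamma^{d}
\left(1+\gamma^{2}|x|^{2}\right)^{-(d+\sigma)/2}\ ,\qquad\gamma\in(0,1]\ ,
\label{Kac}
\end{equation}
where $\lambda>0$ and $c_{\sigma}$ is such that the integral over $\R^{d}$
equals $\lambda$. It is summable, so that (\ref{model}) is a short-range
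model in the sense of \cite{BPY}. The associated mean-field model has
$J=\lambda/|\Lambda|$. Two facts are known:\medskip

\noindent\textbf{Observation 1:} As $\gamma\to0$, the KMS states of
(\ref{model}) accumulate in the set $\mathit{\Omega}$ of equilibrium states
of the mean-field model \cite{BPR}.\medskip

\noindent\textbf{Observation 2:} In each extreme state of $\mathit{\Omega}$,
the expectation of $b$ belongs to a compact set $\mathcal{C}\subseteq\R^{N}$
of solutions of the gap equation \cite{BP}.\medskip

\noindent Two obstacles prevent one from deducing a phase transition:\medskip

\noindent\textbf{Problem (a):} Long-range order is measured by
$\Delta_{b}(\omega)\doteq\lim_{L}\omega(|\overline{b}_{L}|^{2})$, which is
not weak$^{\ast}$-continuous. A unique, symmetric KMS state can converge to a
mixture of ordered mean-field phases. This is what happens for quantum spin
chains with $\sigma>1$, whose KMS state is unique \cite{Araki1d}.\medskip

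\noindent\textbf{Problem (b):} Nothing is known about $\Phi$. It may have a
sign problem and phase transitions of its own, and no expansion is
available.\medskip

\noindent Both are overcome by the following infrared bound. In this
introduction we assume that either $\sigma\in(0,1)$ and $\Phi$ is
reflection-symmetric (Definition \ref{def refl}), or $\sigma\leq\sigma_{d}$
and $\Phi$ is arbitrary. Here $\sigma_{d}>0$ depends only on the dimension.
Put $\eta(L)\doteq L^{\sigma-1}\ln^{3}L$ in the first case and
$\eta(L)\doteq L^{-1/12}$ in the second.

\begin{theorem}
There is a constant $C$ such that, for all $\gamma\in(0,1]$, all temperatures
$T\geq0$ and all translation-invariant equilibrium states $\omega$ of
(\ref{model})--(\ref{Kac}),
\[
0\leq\omega(|\overline{b}_{L}|^{2})-\Delta_{b}(\omega)\leq C(1+T)\,\eta(L)\ ,
\qquad L\geq2\ .
\]
\end{theorem}

\noindent See Theorem \ref{thm IR}, which also covers pure power laws. Order
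that is present at one sufficiently large scale therefore persists at all
scales. For $d=1$, the rate $L^{\sigma-1}$ is the one that reflection
positivity gives when it is available. The theorem makes $\Delta_{b}$
continuous on equilibrium states, and this has the following consequence:

\begin{theorem}
Every accumulation point $\omega$, as $\gamma\to0$, of ergodic equilibrium
states of (\ref{model})--(\ref{Kac}) satisfies $c\doteq\omega(b)\in
\mathcal{C}$ and is an equilibrium state of the Bogoliubov approximation with
parameter $c$. In particular, if a group of symmetries has no fixed point in
$\mathcal{C}$, then it is spontaneously broken for all small $\gamma>0$.
\end{theorem}

\noindent See Theorem \ref{thm pure} and Corollary \ref{cor SSB}. For models
that are simple in the sense of \cite{BPY} and whose phases form one orbit,
such as the BCS model, we obtain moreover that $\mathit{\Omega}$ is
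\emph{exactly} the set of limits of translation-invariant KMS states.

In particular, the mean-field criteria of Stoner and Thouless become
sufficient conditions for ferromagnetism and superconductivity in Hubbard
models with a summable attraction, for any filling and either sign of the
Hubbard coupling (Corollary \ref{cor Hubbard}). No Kac scaling is needed for
the quantum Heisenberg ferromagnet with couplings $|x-y|^{-d-\sigma}$
(Corollary \ref{cor Heis}).

The proof is variational. We cut a cube of side $\ell$ out of an equilibrium
state, modify its state so that the few collective variables seen from
outside hardly fluctuate, and tile the lattice with copies of the result.
This costs a free energy of order $\ell^{-1}\ln^{3}\ell$ per site, whatever
$\Phi$ is. It removes the modes with wave vector $|k|\lesssim\ell^{-1}$,
whose energy per unit weight is of order $|k|^{\sigma}$. The gain exceeds the
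cost when $\sigma<1$, unless these modes carry little weight.

Tiling by mirror images is borrowed from chessboard estimates \cite{FILS},
but serves here only to build a trial state. The suppression of fluctuations
is a form of the approximating Hamiltonian method \cite{Bog}, and its
logarithmic cost per variable parallels a classical result of Eldan
\cite{Eldan}. The count of collective variables uses the idea behind
multipole expansions \cite{GR}.

Section \ref{sec alg} fixes the algebraic setting and Section \ref{sec
models} the models. The trial states are constructed in Section \ref{sec
block}. The main results are stated and proven in Section \ref{sec main}.

\begin{remark}[Decay of the attraction]
\mbox{ }\newline
Our results do not cover attractions of finite range or with exponential
decay. The restriction cannot be lifted at this level of generality: no
infrared bound that is uniform in $\Phi$ and down to $T=0$ exists when
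$\sum_{x}|x|J(x)<\infty$, in any dimension (Proposition \ref{prop opt}). We
leave open the borderline $\sigma=1$, as well as the range
$\sigma_{d}<\sigma<1$ without reflection symmetry.
\end{remark}

\begin{remark}[Quantum spin systems]
\mbox{ }\newline
The paper is written for fermions. For quantum spins, declare every
observable and every state to be even. The proofs are then unchanged.
\end{remark}

\section{Algebraic Setting for Lattice Fermions\label{sec alg}}

\subsection{Observables and Order Parameter}

Fix $d\geq1$ and a finite spin set. Let $\U$ be the CAR $C^{\ast}$-algebra
generated by the elements $a_{x,\mathrm{s}}$, with $x\in\Z^{d}$, and let
$\U_{X}$ be the subalgebra of a set $X\subseteq\Z^{d}$. Even elements with
disjoint supports commute. Translations are denoted by $\alpha_{x}$, the
Euclidean norm by $|x|$, and $\Lambda_{L}\doteq\{-L,\ldots,L\}^{d}$.

The \emph{order parameter} is a fixed family $b=(b^{1},\ldots,b^{N})$ of
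self-adjoint even elements of some $\U_{\Lambda_{R}}$. We write
\[
b_{x}\doteq\alpha_{x}(b)\ ,\qquad
b_{x}\cdot b_{y}\doteq\sum_{i=1}^{N}b_{x}^{i}b_{y}^{i}\ ,\qquad
\overline{b}_{L}\doteq\frac{1}{|\Lambda_{L}|}\sum_{x\in\Lambda_{L}}b_{x}\ ,
\qquad|\overline{b}_{L}|^{2}\doteq\overline{b}_{L}\cdot\overline{b}_{L}\ .
\]

\subsection{Translation-Invariant States}

We recall some standard facts from \cite[Chapter 1]{BP} and \cite[Sections
10--11]{AM}. The set $E_{1}$ of translation-invariant states is a metrizable
weak$^{\ast}$-compact Choquet simplex. Its extreme points are the
\emph{ergodic} states, and each $\rho\in E_{1}$ is the barycenter of a unique
probability measure $\mu_{\rho}$ carried by them. If $\rho$ lies in a closed
face of $E_{1}$, then this face carries $\mu_{\rho}$.

Let $S$ be the von Neumann entropy. The entropy density $s$ is bounded,
affine and upper semi-continuous on $E_{1}$. It satisfies
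$|B|s(\rho)\leq S(\rho_{B})$ for the restriction $\rho_{B}$ of $\rho$ to any
cube $B$. Even states on disjoint regions have a product extension, on which
$S$ is additive.

By Bochner's theorem, each $\rho\in E_{1}$ defines a positive measure
$\Gamma_{\rho}$ on the torus $(-\pi,\pi]^{d}$, its \emph{structure factor},
through
\[
\rho(b_{x}\cdot b_{y})=\int\e^{ik\cdot(y-x)}\,\Gamma_{\rho}(\dd k)\ .
\]
Its mass is at most $\sum_{i}\|b^{i}\|^{2}$, and weak$^{\ast}$ convergence of
states implies weak convergence of structure factors. The space-averaging
functional of \cite{BP} is
\begin{equation}
\Delta_{b}(\rho)\doteq\lim_{L\to\infty}\rho(|\overline{b}_{L}|^{2})
=\Gamma_{\rho}(\{0\})=\int|\hat{\rho}(b)|^{2}\,\mu_{\rho}(\dd\hat{\rho})\ .
\label{Delta}
\end{equation}
Thus $\Delta_{b}(\rho)\geq|\rho(b)|^{2}$, with equality iff
$\hat{\rho}(b)=\rho(b)$ for $\mu_{\rho}$-almost all $\hat{\rho}$.

\section{Infinite Volume Models\label{sec models}}

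\subsection{Short-Range Interactions}

Let $\mathcal{W}$ be the space of families $\Phi=(\Phi_{X})$ of self-adjoint
even elements $\Phi_{X}\in\U_{X}$, indexed by finite sets, such that
$\Phi_{X+x}=\alpha_{x}(\Phi_{X})$ and
\[
\|\Phi\|\doteq\sum_{X\ni0}\left(|X|+\diam X\right)\|\Phi_{X}\|<\infty\ .
\]
The local Hamiltonians are $U_{\Lambda}^{\Phi}\doteq\sum_{X\subseteq\Lambda}
\Phi_{X}$ and the energy density is
$e_{\Phi}(\rho)\doteq\sum_{X\ni0}\rho(\Phi_{X})/|X|$. For a cube $B$ of side
$\ell$, the surface energy satisfies
\begin{equation}
\sum_{X\cap B\neq\emptyset,\ X\not\subseteq B}\|\Phi_{X}\|
\leq2d\,\ell^{d-1}\|\Phi\|\ ,
\label{surface}
\end{equation}
and the left-hand side bounds $|\rho(U_{B}^{\Phi})-|B|e_{\Phi}(\rho)|$ for
$\rho\in E_{1}$.

\begin{definition}[Reflection symmetry]
\label{def refl}\mbox{ }\newline
Let $r_{j}$ change the sign of the $j$-th coordinate. We call $\Phi$
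reflection-symmetric if, for $j=1,\ldots,d$, there is an automorphism
$\vartheta_{j}$ of $\U$, commuting with the parity automorphism, such that
$\vartheta_{j}(\U_{X})=\U_{r_{j}X}$, $\vartheta_{j}(\Phi_{X})=\Phi_{r_{j}X}$
and $\vartheta_{j}(b_{x})=b_{r_{j}x}$ for all $X$ and $x$.
\end{definition}

\noindent This is a mere symmetry and involves no positivity.

\subsection{Summable Attractions}

For $t>0$, let $Z_{t}\doteq\sum_{n\in\Z}\e^{-tn^{2}}$ and
$g_{t}(x)\doteq Z_{t}^{-d}\e^{-t|x|^{2}}$, a probability distribution on
$\Z^{d}$. By Poisson summation and comparison with an integral,
\begin{equation}
\sqrt{\pi}\leq\sqrt{t}\,Z_{t}\leq\sqrt{\pi}+\sqrt{t}\ .
\label{Zt}
\end{equation}
We write $\hat{g}(k)\doteq\sum_{x}g(x)\e^{ik\cdot x}$.

\begin{definition}[Attractions]
\mbox{ }\newline
An attraction is a function $J=\int g_{t}\,\nu(\dd t)$, where $\nu$ is a
finite positive measure on $(0,\infty)$. Its strength beyond the range $r>0$
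is $\Theta(r)\doteq\nu((0,r^{-2}])$.
\end{definition}

\noindent The total mass of $\nu$ is $\hat{J}(0)$. We consider two
alternative conditions on a pair $(\Phi,J)$, with constants $\theta>0$ and
$\sigma\in(0,1)$:

\begin{itemize}
\item[(A)] $\Phi$ is reflection-symmetric and
$\Theta(r)\geq\theta r^{-\sigma}$ for all $r\geq1$.

\item[(B)] $\Theta(1)\geq\theta$ and
$\Theta(2r)\geq(1-\varepsilon_{d})\Theta(r)$ for all $r>0$.
\end{itemize}

\noindent The number $\varepsilon_{d}>0$ depends only on $d$ and is fixed in
the proof of Theorem \ref{thm IR}. Condition (B) puts no restriction on
$\Phi\in\mathcal{W}$.

\begin{lemma}[Kac potentials and power laws]
\label{lem pot}\mbox{ }\newline
There is $\sigma_{d}\in(0,1)$ such that the following holds for $\lambda>0$
and $\sigma\in(0,1)$.\newline
\emph{(i)} The potentials (\ref{Kac}) are attractions with
$\sup_{\gamma}\hat{J}_{\gamma}(0)<\infty$. They obey the bound on $\Theta$ in
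(A), and also (B) if $\sigma\leq\sigma_{d}$, with $\theta$ independent of
$\gamma\in(0,1]$.\newline
\emph{(ii)} As $\gamma\to0$, $\hat{J}_{\gamma}(0)\to\lambda$, and
$\hat{J}_{\gamma}\to0$ uniformly outside any neighborhood of $0$.\newline
\emph{(iii)} There is an attraction $J$, obeying the same bounds on $\Theta$,
such that $J(x)-|x|^{-d-\sigma}$ decays exponentially.
\end{lemma}

\begin{proof}
For $y,p>0$, $y^{-p}$ is proportional to
$\int_{0}^{\infty}\e^{-uy}u^{p-1}\dd u$. Take $p=(d+\sigma)/2$ and
$y=1+\gamma^{2}|x|^{2}$. In the variable $u=t/\gamma^{2}$, the measure $\nu$
of $J_{\gamma}$ is then
\[
\kappa\,(\sqrt{t}Z_{t})^{d}\,\e^{-u}u^{\sigma/2-1}\,\dd u\ ,
\]
with $\kappa>0$ independent of $\gamma$. By (\ref{Zt}), the factor
$(\sqrt{t}Z_{t})^{d}$ lies between $1$ and $(2+\sqrt{u})^{d}$. Hence the
total mass is bounded and, with $u_{0}\doteq\min\{1,(\gamma r)^{-2}\}$,
\[
\Theta(r)\geq\frac{2\kappa}{\e\sigma}\,u_{0}^{\sigma/2}\ ,\qquad
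\Theta(r)-\Theta(2r)\leq C_{d}\,\kappa\,u_{0}^{\sigma/2}\ ,
\]
where $C_{d}$ depends only on $d$. This proves (i). For (iii), take
$y=|x|^{2}$ and keep only $u\leq1$. The same two estimates hold with
$\gamma=1$, and the omitted part is $O(\e^{-|x|^{2}})$ for $x\neq0$. In (ii),
the first limit is that of a Riemann sum. The second follows from
$|1-\e^{ik_{j}}|\,|\hat{J}_{\gamma}(k)|\leq
\sum_{x}|J_{\gamma}(x+e_{j})-J_{\gamma}(x)|=O(\gamma)$.
\end{proof}

\subsection{Equilibrium States and Pure Phases}

At temperature $T\geq0$, the free energy density of (\ref{model}) is
\[
f(\rho)\doteq f_{\Phi}(\rho)-\int\hat{J}\,\dd\Gamma_{\rho}\ ,\qquad
f_{\Phi}\doteq e_{\Phi}-Ts\ ,\qquad\rho\in E_{1}\ .
\]
It is affine and lower semi-continuous. Its minimizers, the \emph{equilibrium
states}, thus form a non-empty closed face $\mathit{M}(T,\Phi,J)$ of $E_{1}$.
The values of the order parameter in the pure phases form the set
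\[
\mathcal{O}(T,\Phi,J)\doteq
\{\omega(b):\omega\in\mathit{M}(T,\Phi,J)\text{ is ergodic}\}\subseteq\R^{N}\ .
\]

Suppose that $J(x)$ and $\sum_{X\ni0,x}\|\Phi_{X}\|$ are
$O(|x|^{-d-\epsilon})$ for some $\epsilon>0$, as in all our examples. Then
(\ref{model}) generates a strongly continuous dynamics on $\U$. For $T>0$,
$\mathit{M}(T,\Phi,J)$ is exactly the set of its translation-invariant KMS
states at inverse temperature $1/T$, see \cite{AM} and \cite[Theorem
3.1]{BPY}. Our proofs use only the variational definition.

\subsection{Mean-Field Models and the Kac Limit}

The mean-field model with Hamiltonians
$U_{\Lambda_{L}}^{\Phi}-\lambda|\Lambda_{L}|\,|\overline{b}_{L}|^{2}$ is
purely attractive in the terminology of \cite{BP,BPY}. Its free energy
density is
\[
f_{\mathfrak{m}}\doteq f_{\Phi}-\lambda\Delta_{b}\ ,
\]
which is again affine and lower semi-continuous. Its minimizers form a closed
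face $\mathit{\Omega}$ of $E_{1}$. For $c\in\R^{N}$, the \emph{Bogoliubov
approximation} $\Phi(c)\in\mathcal{W}$ is obtained by adding the terms
$-2\lambda c\cdot b_{x}$ to $\Phi$. Let $\mathcal{C}=\mathcal{C}(T,\Phi)$ be
the non-empty compact set of minimizers of
$c\mapsto\lambda|c|^{2}+\inf f_{\Phi(c)}$.

The next two lemmata are versions of results of \cite{BP} and \cite{BPR},
respectively. We include their short proofs.

\begin{lemma}[Gap equation]
\label{lem gap}\mbox{ }\newline
If $\omega\in\mathit{\Omega}$ and $\Delta_{b}(\omega)=|\omega(b)|^{2}$, then
$c\doteq\omega(b)\in\mathcal{C}$ and $\omega\in\mathit{M}(T,\Phi(c),0)$.
\end{lemma}

\begin{proof}
For all $\rho\in E_{1}$ and $c'\in\R^{N}$,
$f_{\mathfrak{m}}(\rho)\leq f_{\Phi}(\rho)-\lambda|\rho(b)|^{2}\leq
f_{\Phi(c')}(\rho)+\lambda|c'|^{2}$. Both inequalities are equalities at
$(\rho,c')=(\omega,c)$. This pair therefore minimizes the right-hand side.
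\end{proof}

\begin{lemma}[Kac limit of equilibrium states]
\label{lem Kac}\mbox{ }\newline
Let $T_{n}\to T$, $\|\Phi_{n}-\Phi\|\to0$ and $\gamma_{n}\to0$. If
$\omega_{n}\in\mathit{M}(T_{n},\Phi_{n},J_{\gamma_{n}})$ converges
weak$^{\ast}$ to $\omega$, then $\omega\in\mathit{\Omega}$.
\end{lemma}

\begin{proof}
Let $f_{n}$ be the free energy density of the $n$-th model. By Lemma
\ref{lem pot} (ii), $f_{n}(\rho)\to f_{\mathfrak{m}}(\rho)$ for each
$\rho\in E_{1}$. By the same lemma and weak convergence,
$\limsup_{n}\int\hat{J}_{\gamma_{n}}\dd\Gamma_{\omega_{n}}\leq
\lambda\Gamma_{\omega}(\{|k|\leq\epsilon\})$ for every $\epsilon>0$. Letting
$\epsilon\to0$ and using the lower semi-continuity of $f_{\Phi}$, we get
$f_{\mathfrak{m}}(\omega)\leq\liminf_{n}f_{n}(\omega_{n})\leq
\lim_{n}f_{n}(\rho)=f_{\mathfrak{m}}(\rho)$.
\end{proof}

\section{Trial States Built from a Single Block\label{sec block}}

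In this section $\ell\geq2$ is an integer, $I\doteq\{0,\ldots,\ell-1\}$ and
$B\doteq I^{d}$. The translates of $B$ by $\ell\Z^{d}$ are called
\emph{blocks}. Constants $C_{d}$ depend only on $d$. Constants $C$ depend
only on $d$, $b$ and upper bounds for $\|\Phi\|$ and $\hat{J}(0)$.

\subsection{Folded Potentials}

We use two maps $\varphi:\Z\to I$, each equal to the identity on $I$. The
\emph{periodic folding} is $\ell$-periodic. The \emph{mirror folding} is
$2\ell$-periodic and satisfies $\varphi(2\ell-1-x)=\varphi(x)$. Both act on
$\Z^{d}$ coordinatewise.

For a summable function $g\geq0$ on $\Z^{d}$ that is even in each coordinate,
define the matrices
\[
g^{\varphi}(x,y)\doteq\sum_{z\in\varphi^{-1}(y)}g(x-z)\ ,\qquad
g|_{B}(x,y)\doteq g(x-y)\ ,\qquad x,y\in B\ .
\]
The matrix $g^{\varphi}$ is symmetric and its rows sum to $\hat{g}(0)$. In
the periodic case it is diagonalized by the functions $\e^{iq\cdot x}$ with
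$q\in(2\pi/\ell)B$. In the mirror case it is diagonalized by the functions
$\prod_{j}\cos(q_{j}(x_{j}+1/2))$ with $q\in(\pi/\ell)B$. In both cases the
eigenvalues are $\hat{g}(q)$, because these functions are invariant under
$\varphi$.

Let $\psi_{k}(x)\doteq\ell^{-d/2}\e^{ik\cdot x}$ for $x\in B$. The energy
gained by folding a mode of wave vector $k$ is
\[
W(k)\doteq\langle\psi_{k},J^{\varphi}\psi_{k}\rangle-\hat{J}(k)
=\int W_{t}(k)\,\nu(\dd t)\ ,\qquad
W_{t}(k)\doteq\langle\psi_{k},g_{t}^{\varphi}\psi_{k}\rangle-\hat{g}_{t}(k)\ .
\]
Note that $W(0)=0$. For $u>0$, set $[u]\doteq\min\{u,1/u\}$.

\begin{lemma}[Energy gained by folding]
\label{lem gain}\mbox{ }\newline
Let $k\neq0$ and $t>0$.\newline
\emph{(i)} For both foldings, $W_{t}(k)\geq1/6$ if $|k|\leq1/\ell$ and
$t\leq|k|^{2}/4$.\newline
\emph{(ii)} For the mirror folding, $W_{t}(k)\geq0$.\newline
\emph{(iii)} For the periodic folding,
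$W_{t}(k)\geq-C_{d}\,[\ell\sqrt{t}]^{1/2}\,[\ell|k|]^{1/3}$.
\end{lemma}

\begin{proof}
By Jacobi's triple product formula \cite[Section 21.3]{WW},
$\hat{g}_{t}(k)=\prod_{j}G_{t}(\cos k_{j})$, where
\[
G_{t}(y)\doteq\prod_{n\geq1}
\left(1-\frac{2a_{n}(1-y)}{(1+a_{n})^{2}}\right)\ ,\qquad
a_{n}\doteq\e^{-(2n-1)t}\ .
\]
Each factor is non-negative, increasing and affine on $[-1,1]$. So $G_{t}$ is
non-negative, increasing and convex there. Since $(1+a_{n})^{2}\leq4$ and
$\sum_{n}a_{n}=1/(2\sinh t)$,
\begin{equation}
0\leq\hat{g}_{t}(k)\leq
\exp\Big(-\frac{\sum_{j}\sin^{2}(k_{j}/2)}{2\sinh t}\Big)\ .
\label{ghat}
\end{equation}
In particular, $g_{t}^{\varphi}$ is positive semi-definite, with eigenvalue
$1$ on constants. If $X,X'$ are independent and uniform on $B$, then
\begin{equation}
\langle\psi_{k},g_{t}^{\varphi}\psi_{k}\rangle\geq
|\langle\psi_{0},\psi_{k}\rangle|^{2}=\mathbb{E}\cos(k\cdot(X-X'))
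\geq1-\ell^{2}|k|^{2}/12\ .
\label{fejer}
\end{equation}

(i) Here $\sin^{2}(k_{j}/2)\geq k_{j}^{2}/5$ and $2\sinh t\leq12t/5$. So
(\ref{ghat}) gives $\hat{g}_{t}(k)\leq\e^{-1/3}<3/4$, while (\ref{fejer}) is
at least $11/12$.

(ii) Both terms of $W_{t}$ factorize over the coordinates into non-negative
factors, so we may take $d=1$. Let $D$ be the mirror folding of the uniform
distribution on $\{-1,1\}$. Its eigenvalues are $\cos q$, hence
$g_{t}^{\varphi}=G_{t}(D)$. Moreover,
$\langle\psi_{k},D\psi_{k}\rangle=(1-\ell^{-1})\cos k+\ell^{-1}\geq\cos k$.
Jensen's inequality and the monotonicity of $G_{t}$ give
$\langle\psi_{k},G_{t}(D)\psi_{k}\rangle\geq G_{t}(\cos k)$.

(iii) Put $u\doteq1/(\ell\sqrt{t})$ and $v\doteq\ell|k|$. By (\ref{fejer}),
$-W_{t}(k)\leq v^{2}$. We also have
$-W_{t}(k)\leq\hat{g}_{t}(k)\leq C_{d}\,t/|k|^{2}=C_{d}(uv)^{-2}$. This
follows from (\ref{ghat}) if $t\leq1$ and is trivial if $t>1$. Finally, let
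$Y$ have law $g_{t}$ and be independent of $X$. Then
$W_{t}(k)=\mathbb{E}(\e^{ik\cdot(\varphi(X+Y)-X)}-\e^{ik\cdot Y})$, so
\[
|W_{t}(k)|\leq2\,\mathbb{P}(X+Y\notin B)\leq
\frac{2}{\ell}\sum_{j}\mathbb{E}|Y_{j}|\leq C_{d}\,u\ .
\]
Thus $-W_{t}(k)\leq C_{d}\,m$ with $m\doteq\min\{u,v^{2},(uv)^{-2}\}$. Now
$m^{2}\leq v^{2}(uv)^{-2}$ gives $m\leq1/u$, and $m^{3}\leq u^{2}(uv)^{-2}$
gives $m\leq v^{-2/3}$. Hence $m\leq[u]$ and $m\leq[v]^{2/3}$. Take the
geometric mean of these two bounds.
\end{proof}

The interaction of a block with its images involves few collective variables:

\begin{lemma}[Collective variables of a block]
\label{lem rank}\mbox{ }\newline
There is a sum $Q=P_{1}+\cdots+P_{d}$ of real orthogonal projections on
$\ell^{2}(B)$ such that
\[
\Tr Q\leq C_{d}\,\ell^{d-1}\ln^{2}\ell\ ,\qquad
\max_{x}\sum_{y}|Q(x,y)|\leq C_{d}\ln\ell\ ,
\]
and, for both foldings,
$J^{\varphi}-J|_{B}\leq\hat{J}(0)\,(Q+\ell^{-1})$ as quadratic forms.
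\end{lemma}

\begin{proof}
We first work in one dimension. Split $I$ into two halves, and group the
points of each half according to the integer part of
$\log_{2}\dist(x,\Z\setminus I)$. This partitions $I$ into at most
$2(1+\log_{2}\ell)$ intervals. If $[x_{0}-\varrho,x_{0}+\varrho]$ is the
convex hull of one of them, then $|x_{0}-z|\geq3\varrho$ for all integers
$z\notin I$. Let $P$ be the orthogonal projection onto the functions that are
polynomials of degree less than $K$ on each interval. The integer $K$ is
chosen below.

Fix an integer $z\notin I$. For complex $\zeta$ with $|\zeta|\leq2/3$, one
has $\mathrm{Re}(1+\zeta)^{2}\geq1/18$. Therefore, on the complex disc
$|x-x_{0}|\leq2\varrho$,
\[
|\e^{-t(x-z)^{2}}|\leq\e^{-t\dist(z,I)^{2}/18}\ .
\]
By Cauchy's estimates, the Taylor polynomial of degree $K-1$ at $x_{0}$
approximates this function on the interval, up to $2^{1-K}$ times the
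right-hand side. Let $h_{t}\doteq g_{t}^{\varphi}-g_{t}|_{I}$. This matrix is
symmetric with $\|h_{t}\|\leq1$. Its columns are sums of the functions
$g_{t}(\cdot-z)$, each $z\notin I$ occurring exactly once. Summing the norms
of the columns and using (\ref{Zt}), we obtain
\[
\|(1-P)h_{t}\|\leq\sqrt{\ell}\,2^{1-K}Z_{t}^{-1}
\sum_{z\notin I}\e^{-t\dist(z,I)^{2}/18}\leq10\sqrt{\ell}\,2^{-K}\ .
\]
Choose $K\leq C_{d}\ln\ell$ such that this is at most $1/(2d\ell)$. Then
$\Tr P\leq C_{d}\ln^{2}\ell$.

Consider now an interval of the partition with $n$ points, and a real
polynomial $p$ of degree less than $K$, with supremum norm $\|p\|_{\infty}$
on the convex hull. Markov's inequality reads
$\|p'\|_{\infty}\leq2K^{2}\|p\|_{\infty}/(n-1)$. If $n\geq16K^{2}$, it shows
that $|p|\geq\|p\|_{\infty}/2$ at no fewer than $n/(8K^{2})$ points of the
interval. Hence $p(x)^{2}\leq32K^{2}n^{-1}\sum_{y}p(y)^{2}$, which means
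$P(x,x)\leq32K^{2}/n$. The last bound is trivial if $n<16K^{2}$. By the
Cauchy--Schwarz inequality,
$\sum_{y}|P(x,y)|\leq(nP(x,x))^{1/2}\leq6K$.

In dimension $d$, let $P_{j}$ be $P$ acting on the $j$-th coordinate. By
telescoping, $g_{t}^{\varphi}-g_{t}|_{B}=\sum_{j}V_{j}$, where $V_{j}$ is a
tensor product of symmetric contractions whose $j$-th factor is $h_{t}$. Thus
$\|V_{j}-P_{j}V_{j}P_{j}\|\leq1/(d\ell)$ and $V_{j}\leq P_{j}+1/(d\ell)$. Sum
over $j$ and integrate with respect to $\nu$.
\end{proof}

\subsection{The Cost of Suppressing Fluctuations}

Write $\Var_{\rho}(A)\doteq\rho(A^{2})-\rho(A)^{2}$.

\begin{lemma}[Pinning of collective variables]
\label{lem pin}\mbox{ }\newline
Let $H,A_{1},\ldots,A_{n}\in\U_{B}$ be self-adjoint and even, with
$\|A_{i}\|^{2}\leq a$, and set
\[
H(u,c)\doteq H+u\sum_{i}(A_{i}-c_{i})^{2}\ ,\qquad u\in[0,1],\ c\in\R^{n}\ .
\]
Assume that $\|[A_{i},[H(u,c),A_{i}]]\|\leq\kappa$ for all $i$ and $u$,
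whenever $c$ is the expectation of $(A_{1},\ldots,A_{n})$ in some state. Then
for each $T\geq0$ there is an even state $\rho$ on $\U_{B}$ such that
\[
\rho(H)-TS(\rho)+\sum_{i}\Var_{\rho}(A_{i})\leq
\min_{\rho'}\{\rho'(H)-TS(\rho')\}
+n\left(1+T\ln(1+2a)+\sqrt{\kappa}\right)\ .
\]
\end{lemma}

\begin{proof}
By compactness we may assume that $T>0$. Let
$F(u,c)\doteq-T\ln\Tr\e^{-H(u,c)/T}$. By the Gibbs variational principle,
\[
F(u)\doteq\min_{c}F(u,c)
=\min_{\rho}\Big\{\rho(H)-TS(\rho)+u\sum_{i}\Var_{\rho}(A_{i})\Big\}\ .
\]
This function is Lipschitz on $[0,1]$. For $u>0$, pick a minimizer $c$ and
let $\rho_{u}$ be the Gibbs state of $H(u,c)$, which is even. The first-order
condition gives $c_{i}=\rho_{u}(A_{i})$. So $\rho_{u}$ attains the second
minimum, and $F'(u)=\sum_{i}\Var_{\rho_{u}}(A_{i})$ wherever $F$ is
differentiable.

Fix $i$ and put $A\doteq A_{i}-c_{i}$. Let $E_{m}$ and $p_{m}$ be the
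eigenvalues and Gibbs weights of $H(u,c)$. In its eigenbasis, define
\[
y_{mm'}\doteq\frac{E_{m'}-E_{m}}{2T}\ ,\qquad
w_{mm'}\doteq\frac{p_{m}-p_{m'}}{2y_{mm'}}\,|A_{mm'}|^{2}\geq0\ ,
\]
the last fraction being $p_{m}$ if $y_{mm'}=0$. The Duhamel variance is
$D\doteq\sum w_{mm'}$, and
\[
\Var_{\rho_{u}}(A_{i})=\sum w_{mm'}\,y_{mm'}\coth y_{mm'}\ ,\qquad
\rho_{u}([A,[H(u,c),A]])=4T\sum w_{mm'}\,y_{mm'}^{2}\ .
\]
Since $1\leq y\coth y\leq1+|y|$, we obtain, as in \cite[Section 3]{DLS},
\[
D\leq\Var_{\rho_{u}}(A_{i})\leq D+\sqrt{D\kappa/(4T)}\ .
\]
In particular $D\leq a$. The second-order condition at the minimizer reads
$0\leq\partial_{c_{i}}^{2}F(u,c)=2u-4u^{2}D/T$, that is, $D\leq T/(2u)$.
Therefore
\[
\Var_{\rho_{u}}(A_{i})\leq\frac{2aT}{T+2au}+\sqrt{\frac{\kappa}{8u}}\ .
\]
Integration over $u$ gives
$F(1)-F(0)\leq n(T\ln(1+2a/T)+\sqrt{\kappa})$. Finally,
$T\ln(1+2a/T)\leq T\ln(1+2a)+1$. Take $\rho=\rho_{1}$.
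\end{proof}

\subsection{An Inequality for All Equilibrium States}

\begin{proposition}[Folding gains at most a surface energy]
\label{prop key}\mbox{ }\newline
Let $\Phi\in\mathcal{W}$, let $J$ be an attraction and let
$\omega\in\mathit{M}(T,\Phi,J)$. For the periodic folding, and also for the
mirror folding if $\Phi$ is reflection-symmetric,
\[
\int W(k)\,\Gamma_{\omega}(\dd k)\leq C(1+T)\,\frac{\ln^{3}\ell}{\ell}\ .
\]
\end{proposition}

\begin{proof}
Let $\tilde{b}_{x}\doteq b_{x}$ if $x+\Lambda_{R}$ is contained in a block,
and $\tilde{b}_{x}\doteq0$ otherwise. The two differ on at most
$C\ell^{d-1}$ sites per block. Define
\[
H\doteq U_{B}^{\Phi}-\sum_{x,y\in B}J^{\varphi}(x,y)\,
\tilde{b}_{x}\cdot\tilde{b}_{y}\in\U_{B}\ ,\qquad
\mathcal{F}(\rho)\doteq\rho(H)-TS(\rho)\ .
\]

\noindent\emph{Step 1: Restriction of $\omega$.} By the definition of
$\Gamma_{\omega}$,
\[
\sum_{x,y\in B}J^{\varphi}(x,y)\,\omega(b_{x}\cdot b_{y})
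=|B|\int(\hat{J}+W)\,\dd\Gamma_{\omega}\ .
\]
The rows of $J^{\varphi}$ sum to $\hat{J}(0)$, so replacing $b$ with
$\tilde{b}$ changes this by at most $C\ell^{d-1}$. With (\ref{surface}) and
$S(\omega_{B})\geq|B|s(\omega)$, we get
\begin{equation}
\mathcal{F}(\omega_{B})\leq|B|f(\omega)-|B|\int W\,\dd\Gamma_{\omega}
+C\ell^{d-1}\ .
\label{step1}
\end{equation}

\noindent\emph{Step 2: Tiling.} Let $\rho$ be any even state on $\U_{B}$. For
$x,y\in B$, put
\[
m_{x}\doteq\rho(\tilde{b}_{x})\ ,\qquad
\Cov_{\rho}(x,y)\doteq\mathrm{Re}\,
\rho\big((\tilde{b}_{x}-m_{x})\cdot(\tilde{b}_{y}-m_{y})\big)\ .
\]
This matrix is positive semi-definite, with trace at most $C\ell^{d}$.

On every block we place a copy of $\rho$, transported along $\varphi$. In the
periodic case we use translations. In the mirror case we use translations
composed with the automorphisms $\vartheta_{j}$, chosen $2\ell$-periodically.
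Each copy is even and has entropy $S(\rho)$. In each block $B'$, the
expectation of $U_{B'}^{\Phi}$ is $\rho(U_{B}^{\Phi})$ and that of
$\tilde{b}_{z}$ is $m_{\varphi(z)}$.

Let $\tilde{\rho}$ be the product of these copies and $\bar{\rho}\in E_{1}$
its average over the translations in one period. By additivity and concavity
of the entropy, $|B|s(\bar{\rho})\geq S(\rho)$. If $x\in B$ and $z\notin B$,
then $\tilde{\rho}(\tilde{b}_{x}\cdot\tilde{b}_{z})=m_{x}\cdot
m_{\varphi(z)}$. Since $J$ is even in each coordinate, all blocks contribute
equally to the attraction energy. Up to $C\ell^{d-1}$, this contribution is
\[
-\sum_{x,y\in B}J(x-y)\,\rho(\tilde{b}_{x}\cdot\tilde{b}_{y})
-\sum_{x,y\in B}(J^{\varphi}-J|_{B})(x,y)\,m_{x}\cdot m_{y}\ .
\]
The terms of $\Phi$ that meet several blocks are bounded by (\ref{surface}).
As $\omega$ minimizes $f$, it follows that
\[
|B|f(\omega)\leq|B|f(\bar{\rho})\leq\mathcal{F}(\rho)
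+\Tr\big((J^{\varphi}-J|_{B})\Cov_{\rho}\big)+C\ell^{d-1}\ .
\]
Lemma \ref{lem rank} then yields
\begin{equation}
|B|f(\omega)\leq\mathcal{F}(\rho)+\hat{J}(0)\Tr(Q\Cov_{\rho})+C\ell^{d-1}\ .
\label{step2}
\end{equation}

\noindent\emph{Step 3: Choice of $\rho$.} We apply Lemma \ref{lem pin} to $H$
and the observables
\[
A=\hat{J}(0)^{1/2}\sum_{x\in B}v(x)\,\tilde{b}_{x}^{i}\ ,\qquad
i=1,\ldots,N\ ,
\]
where $v$ runs through real orthonormal bases of the ranges of
$P_{1},\ldots,P_{d}$. Their number is $n\leq C\ell^{d-1}\ln^{2}\ell$, they
satisfy $\|A\|^{2}\leq C\ell^{d}$, and
$\sum_{A}\Var_{\rho}(A)=\hat{J}(0)\Tr(Q\Cov_{\rho})$.

It remains to bound the double commutators. If $c$ is the expectation of
these observables in a state $\rho'$, and
$m_{x}'\doteq\rho'(\tilde{b}_{x})$, then
\[
H(u,c)=H+u\hat{J}(0)\sum_{x,y\in B}Q(x,y)\,
(\tilde{b}_{x}-m_{x}')\cdot(\tilde{b}_{y}-m_{y}')\ .
\]
By the bounds on the rows of $J^{\varphi}$ and $Q$, this is a sum of even
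terms $V_{X}\in\U_{X}$ with
$\sup_{x}\sum_{X\ni x}|X|\,\|V_{X}\|\leq C\ln\ell$. Only the sites of
$X^{+}\doteq X+\Lambda_{3R}$ contribute to $[A,[V_{X},A]]$. So, with $v$
extended by zero,
\[
\|[A,[V_{X},A]]\|\leq C\|V_{X}\|\Big(\sum_{x\in X^{+}}|v(x)|\Big)^{2}
\leq C\,|X|\,\|V_{X}\|\sum_{x\in X^{+}}v(x)^{2}\ .
\]
Summing over $X$ and using $\sum_{x}v(x)^{2}=1$, we can take
$\kappa=C\ln\ell$. Lemma \ref{lem pin} thus provides an even state $\rho$
with
\[
\mathcal{F}(\rho)+\hat{J}(0)\Tr(Q\Cov_{\rho})\leq\mathcal{F}(\omega_{B})
+C(1+T)\,\ell^{d-1}\ln^{3}\ell\ .
\]
Combine this with (\ref{step1}) and (\ref{step2}), and divide by
$|B|=\ell^{d}$.
\end{proof}

\section{Main Results: Infrared Bounds and Symmetry Breaking\label{sec main}}

From now on, the constants $C$ may also depend on $\theta$ and $\sigma$. They
never depend on $T$ or on the state. Set $\eta(L)\doteq L^{\sigma-1}\ln^{3}L$
under (A) and $\eta(L)\doteq L^{-1/12}$ under (B).

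\subsection{The Infrared Bound}

\begin{theorem}[Infrared bound for general quantum lattice systems]
\label{thm IR}\mbox{ }\newline
Let $d\geq1$, $T\geq0$ and $\Phi\in\mathcal{W}$, and let $J$ be an attraction
such that (A) or (B) holds. Then, for all $\omega\in\mathit{M}(T,\Phi,J)$ and
integers $L\geq2$,
\begin{align}
\Gamma_{\omega}(\{0<|k|\leq1/L\})&\leq C(1+T)\,\eta(L)\ ,\label{IR1}\\
0\leq\omega(|\overline{b}_{L}|^{2})-\Delta_{b}(\omega)&\leq C(1+T)\,\eta(L)\ .
\label{IR2}
\end{align}
\end{theorem}

\begin{proof}
For $j\in\Z$, let $\mathcal{S}_{j}\doteq\{k:2^{-j-1}<|k|\leq2^{-j}\}$ and
$y_{j}\doteq\Theta(2^{j})\Gamma_{\omega}(\mathcal{S}_{j})\leq C$. We claim
that
\begin{equation}
\Gamma_{\omega}(\mathcal{S}_{j})\leq C(1+T)\,\eta(2^{j})\ ,\qquad j\geq1\ .
\label{shell}
\end{equation}
Take $\ell=2^{j}$ with $j\geq1$. For $k\in\mathcal{S}_{j}$, Lemma
\ref{lem gain} (i) applies to a set of $t$ whose $\nu$-measure is
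$\Theta(2/|k|)\geq\Theta(2^{j+2})$.

Under (A) we use the mirror folding. By Lemma \ref{lem gain} (i)--(ii), $W$
is non-negative everywhere and at least $\theta\,2^{-(j+2)\sigma}/6$ on
$\mathcal{S}_{j}$. Proposition \ref{prop key} gives (\ref{shell}).

Under (B) we use the periodic folding. Require first that
$1-\varepsilon_{d}\geq2^{-1/12}$, so that
\begin{equation}
\Theta(2^{m}r)\leq2^{|m|/12}\,\Theta(r)\ ,\qquad m\in\Z,\ r>0\ .
\label{doubling}
\end{equation}
The set of $t$ with $2^{m}\ell\leq t^{-1/2}<2^{m+1}\ell$ has $\nu$-measure at
most $\varepsilon_{d}\Theta(2^{m}\ell)$, and $[\ell\sqrt{t}]\leq2^{1-|m|}$ on
it. Hence $\int[\ell\sqrt{t}]^{1/2}\nu(\dd t)\leq
C_{d}\,\varepsilon_{d}\,\Theta(\ell)$. By Lemma \ref{lem gain} (i) and (iii),
\[
W(k)\geq\frac{\Theta(\ell)}{12}\,\mathbf{1}_{\mathcal{S}_{j}}(k)
-C_{d}\,\varepsilon_{d}\,\Theta(\ell)\,[\ell|k|]^{1/3}\ ,\qquad k\neq0\ .
\]
On $\mathcal{S}_{j+m}$ we have $[\ell|k|]\leq2^{1-|m|}$. Proposition
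\ref{prop key} and (\ref{doubling}) therefore give
\[
y_{j}\leq C(1+T)\,2^{-j/6}
+C_{d}\,\varepsilon_{d}\sum_{m\in\Z}2^{-|m|/4}\,y_{j+m}\ .
\]
This holds for $j\geq1$, and also for $j\leq0$ since $y$ is bounded. Now fix
$\varepsilon_{d}$ so small that
$C_{d}\,\varepsilon_{d}\sum_{m}2^{-|m|/12}\leq1/2$. The convolution on the
right-hand side then has norm at most $1/2$ on bounded sequences, and maps
$2^{-j/6}$ to at most $\frac{1}{2}2^{-j/6}$. Iterating the inequality, we get
$y_{j}\leq2C(1+T)2^{-j/6}$. Since $\Theta(2^{j})\geq\theta\,2^{-j/12}$ for
$j\geq0$, (\ref{shell}) follows.

Summing (\ref{shell}) over all $j$ with $2^{j+1}>L$ gives (\ref{IR1}). Next,
\[
\omega(|\overline{b}_{L}|^{2})-\Delta_{b}(\omega)=\int_{k\neq0}
\Big|\frac{1}{|\Lambda_{L}|}\sum_{x\in\Lambda_{L}}\e^{ik\cdot x}\Big|^{2}
\,\Gamma_{\omega}(\dd k)\ ,
\]
and the integrand is at most $C_{d}\min\{1,(L|k|)^{-2}\}$. The region
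$|k|\leq1/L$ is controlled by (\ref{IR1}), and the region $|k|>1/2$
contributes $O(L^{-2})$. The remaining shells contribute at most
$C(1+T)\sum_{2\leq2^{j}<L}(2^{j}/L)^{2}\eta(2^{j})\leq C(1+T)\eta(L)$.
\end{proof}

\subsection{Pure Phases and Their Kac Limit}

Limits of ergodic states need not be ergodic. By Theorem \ref{thm IR},
however, limits of ergodic \emph{equilibrium} states keep a sharp value of
the order parameter:

\begin{theorem}[Limits of pure phases]
\label{thm pure}\mbox{ }\newline
Let $T_{n}\to T$ and $\|\Phi_{n}-\Phi\|\to0$. Assume that the pairs
$(\Phi_{n},J_{n})$ satisfy (A) or (B) with constants independent of $n$. Let
$\omega_{n}\in\mathit{M}(T_{n},\Phi_{n},J_{n})$ be ergodic states converging
weak$^{\ast}$ to $\omega$, and put $c\doteq\omega(b)$.\newline
\emph{(i)} If $J_{n}=J$ for all $n$, then
$c\in\mathcal{O}(T,\Phi,J)$.\newline
\emph{(ii)} If $J_{n}=J_{\gamma_{n}}$ with $\gamma_{n}\to0$, then
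$c\in\mathcal{C}(T,\Phi)$ and
$\omega\in\mathit{\Omega}\cap\mathit{M}(T,\Phi(c),0)$.
\end{theorem}

\begin{proof}
In both cases $\hat{J}_{n}(0)$ is bounded. By ergodicity and (\ref{IR2}),
$\omega_{n}(|\overline{b}_{L}|^{2})\leq|\omega_{n}(b)|^{2}+C(1+T_{n})\eta(L)$,
with $C$ independent of $n$. Let first $n\to\infty$ and then $L\to\infty$.
This gives $\Delta_{b}(\omega)=|c|^{2}$.

In case (ii), apply Lemmata \ref{lem Kac} and \ref{lem gap}. In case (i), the
free energy densities converge uniformly on $E_{1}$, so
$\omega\in\mathit{M}(T,\Phi,J)$ by lower semi-continuity. Almost all ergodic
components $\hat{\omega}$ of $\omega$ belong to this face, and satisfy
$\hat{\omega}(b)=c$ by (\ref{Delta}).
\end{proof}

By (i), the set $\mathcal{O}(T,\Phi,J)$ is compact and depends upper
semi-continuously on $(T,\Phi)$. Thus, if all pure phases are ordered at some
$(T,\Phi)$, the same is true after any small perturbation that preserves (A)
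or (B).

A \emph{symmetry} is an automorphism $\mathrm{g}$ of $\U$ that commutes with
translations, preserves each $\U_{X}$, fixes each $\Phi_{X}$ and acts on $b$
by an orthogonal matrix. The map $\omega\mapsto\omega\circ\mathrm{g}$
preserves ergodicity and the sets $\mathit{M}(T,\Phi,J)$. Following
\cite[Definition 4.4]{BPY}, the mean-field model is called \emph{simple} if
$\mathit{M}(T,\Phi(c),0)$ consists of a single state $\omega_{c}$ for each
$c\in\mathcal{C}$.

\begin{corollary}[Symmetry breaking at nonzero Kac parameter]
\label{cor SSB}\mbox{ }\newline
Let $d\geq1$, $T\geq0$, $\lambda>0$ and $\Phi\in\mathcal{W}$. Assume that
$0<\sigma\leq\sigma_{d}$, or that $\sigma\in(0,1)$ and $\Phi$ is
reflection-symmetric. Let $G$ be a group of symmetries.\newline
\emph{(i)} As $\gamma\to0$,
$\sup\{\dist(c,\mathcal{C}):c\in\mathcal{O}(T,\Phi,J_{\gamma})\}\to0$.\newline
\emph{(ii)} If $G$ has no fixed point in $\mathcal{C}$, then there is
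$\gamma_{0}>0$ such that, for $0<\gamma\leq\gamma_{0}$, no ergodic state of
$\mathit{M}(T,\Phi,J_{\gamma})$ is $G$-invariant.\newline
\emph{(iii)} If the mean-field model is simple and $G$ acts transitively on
$\mathcal{C}$, then a state belongs to $\mathit{\Omega}$ iff it is the
weak$^{\ast}$ limit, as $\gamma\to0$, of states in
$\mathit{M}(T,\Phi,J_{\gamma})$.
\end{corollary}

\begin{proof}
Assertion (i) follows from Lemma \ref{lem pot}, Theorem \ref{thm pure} (ii)
and the compactness of $E_{1}$. It implies (ii), because the compact set
$\mathcal{C}$ is then at positive distance from the subspace of $G$-fixed
vectors.

In (iii), all limits lie in $\mathit{\Omega}$ by Lemma \ref{lem Kac}.
Conversely, the set of limits is convex and closed. The extreme points of
$\mathit{\Omega}$ are ergodic, hence of the form $\omega_{c}$ by Lemma
\ref{lem gap}. By the Krein--Milman theorem, it suffices to approximate each
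$\omega_{c}$. By (i) and transitivity, there are ergodic states in
$\mathit{M}(T,\Phi,J_{\gamma})$ whose expectation of $b$ tends to $c$. By
Theorem \ref{thm pure} (ii), their only accumulation point is $\omega_{c}$.
\end{proof}

\subsection{Superconductivity and Ferromagnetism}

The condition $0\notin\mathcal{C}$ has a familiar form. Define the pressure
in an external field $\zeta\in\R^{N}$ and a generalized susceptibility by
\[
\mathrm{P}(\zeta)\doteq\sup_{\rho\in E_{1}}
\{\zeta\cdot\rho(b)-f_{\Phi}(\rho)\}\ ,\qquad
\chi\doteq\sup_{\zeta\neq0}\frac{2(\mathrm{P}(\zeta)-\mathrm{P}(0))}
{|\zeta|^{2}}\ .
\]
The set $\mathcal{C}$ consists of the maximizers of
$\mathrm{P}(2\lambda c)-\lambda|c|^{2}$. Hence $0\notin\mathcal{C}$ iff
$2\lambda\chi>1$.

Let $\Phi$ be the Hubbard interaction, with Hamiltonians
\[
\sum_{x,y,\mathrm{s}}h(x-y)\,a_{x,\mathrm{s}}^{\ast}a_{y,\mathrm{s}}
+U\sum_{x}a_{x,\uparrow}^{\ast}a_{x,\uparrow}
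a_{x,\downarrow}^{\ast}a_{x,\downarrow}\ ,\qquad U\in\R\ .
\]
The function $h$, which includes the chemical potential, is real, finitely
supported and even in each coordinate. Let $w\neq0$ be another such function,
and put $\xi\doteq\hat{h}$. We consider two order parameters:

\begin{itemize}
\item[(p)] $b$ consists of the real and imaginary parts of the pair operator
$\sum_{z}w(z)(a_{0,\downarrow}a_{z,\uparrow}-a_{0,\uparrow}a_{z,\downarrow})$,
and $G$ is the gauge group $U(1)$. The choices $\hat{w}=1$ and
$\hat{w}=\cos k_{1}-\cos k_{2}$ give $s$- and $d$-wave pairing.

\item[(m)] $b$ is the spin at the origin, and $G$ is the group $SU(2)$ of
spin rotations.
\end{itemize}

\noindent For $T>0$, define respectively
\[
\chi_{0}\doteq\int\hat{w}^{2}\,\frac{\tanh(\xi/2T)}{\xi}\,
\frac{\dd k}{(2\pi)^{d}}\qquad\text{and}\qquad
\chi_{0}\doteq\int\frac{1}{8T\cosh^{2}(\xi/2T)}\,\frac{\dd k}{(2\pi)^{d}}\ .
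\]

\begin{corollary}[Hubbard models with a summable attraction]
\label{cor Hubbard}\mbox{ }\newline
Let $d\geq1$, $\sigma\in(0,1)$ and $T>0$. In both cases (p) and (m):\newline
\emph{(i)} For every $U\in\R$, one has $\chi>0$. If $2\lambda\chi>1$ and
$\gamma>0$ is small enough, then every ergodic KMS state of (\ref{model})
with $J=J_{\gamma}$ satisfies $\omega(b)\neq0$ and breaks $G$.\newline
\emph{(ii)} If $2\lambda\chi_{0}>1$, then $2\lambda\chi>1$ for all
sufficiently small $|U|$.
\end{corollary}

\begin{proof}
The interaction is reflection-symmetric, with
$\vartheta_{j}(a_{x,\mathrm{s}})=a_{r_{j}x,\mathrm{s}}$, and $G$ fixes no
nonzero vector. For $U=0$, the pressure $\mathrm{P}(\zeta)$ is the average
over $k$ of
\[
2T\ln\Big(2\cosh\frac{\sqrt{\xi^{2}+|\zeta|^{2}\hat{w}^{2}}}{2T}\Big)-\xi
\qquad\text{or}\qquad
T\sum_{\pm}\ln\big(1+\e^{-(\xi\pm|\zeta|/2)/T}\big)\ ,
\]
respectively. Its Hessian at $0$ is $\chi_{0}$ times the identity, so
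$\chi\geq\chi_{0}$. The Hubbard term changes $\mathrm{P}$ by at most $|U|$,
which gives (ii). Since $\mathrm{P}$ is unbounded for $U=0$, it is unbounded
for every $U$, and so $\chi>0$. The rest of (i) is Corollary \ref{cor SSB}.
\end{proof}

In case (p), $\chi_{0}\to\infty$ as $T\to0$, provided that $\hat{w}\neq0$ at
some point where $\xi=0$ and $\nabla\xi\neq0$. An arbitrarily small $\lambda$
then suffices at low enough temperature. For $U=0$, the Bogoliubov
approximations are quasi-free and the model is simple \cite[Section
4.4]{BPY}. In case (p), $\mathrm{P}$ is moreover a strictly concave function
of $|\zeta|^{2}$, so $\mathcal{C}$ is a single orbit. Corollary \ref{cor SSB}
(iii) thus applies to the BCS model.

The next application involves no Kac scaling. Let $b_{x}$ be a quantum spin
of magnitude $\mathsf{S}\in\frac{1}{2}\mathbb{N}$.

\begin{corollary}[The long-range quantum Heisenberg ferromagnet]
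\label{cor Heis}\mbox{ }\newline
Let $d\geq1$, $\sigma\in(0,1)$ and $\epsilon>0$. There is $\delta>0$ with the
following property. Let $\Psi\in\mathcal{W}$ satisfy $\|\Psi\|\leq\delta$
and, unless $\sigma\leq\sigma_{d}$, be invariant under the lattice
reflections. Then, for $0\leq T\leq\delta$, every ergodic equilibrium state
of
\[
U_{\Lambda}^{\Psi}-\sum_{x\neq y\in\Lambda}
\frac{b_{x}\cdot b_{y}}{|x-y|^{d+\sigma}}
\]
satisfies $|\omega(b)|\geq\mathsf{S}-\epsilon$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem pot} (iii), the model is of the form (\ref{model}) with
$\Phi=\Phi_{0}+\Psi$, where $\Phi_{0}\in\mathcal{W}$ is invariant under the
lattice reflections, and (A) or (B) holds. Take first $T=0$ and $\Psi=0$. For
$x\neq y$ we have $b_{x}\cdot b_{y}\leq\mathsf{S}^{2}$, and the fully
polarized state saturates all these bounds. Hence every equilibrium state
saturates them, and $\Delta_{b}=\mathsf{S}^{2}$. So
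$\mathcal{O}(0,\Phi_{0},J)$ lies on the sphere of radius $\mathsf{S}$. The
assertion follows from Theorem \ref{thm pure} (i) and compactness.
\end{proof}

\subsection{Necessity of a Slow Decay}

For $\sigma>1$, an arbitrarily weak short-range interaction can twist the
order parameter into a helix of arbitrarily long period. Consider a system
with two spins $1/2$ at each site. Let $b_{x}$ be the first spin and let
$\tau_{x}$, with eigenvalues $\pm1$, be the third Pauli matrix of the second.

\begin{proposition}[No uniform infrared bound for a finite first moment]
\label{prop opt}\mbox{ }\newline
Let $d\geq1$ and let $J$ be an attraction with $\sum_{x}|x|J(x)<\infty$. For
$q\in(0,1)$, there are reflection-symmetric interactions
$\Phi^{q}\in\mathcal{W}$ and states $\omega^{q}\in\mathit{M}(0,\Phi^{q},J)$
such that
\[
\lim_{q\to0}\|\Phi^{q}\|=0\qquad\text{and}\qquad
\Gamma_{\omega^{q}}(\{0<|k|\leq q\})=1/4\ .
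\]
\end{proposition}

\begin{proof}
Let $\mathrm{R}(\phi)$ be the rotation of $\R^{3}$ by the angle $\phi$ about
the third axis. Define $\Phi^{q}$ by requiring that (\ref{model}) be equal to
\[
-\sum_{x,y\in\Lambda}J(x-y)\,
b_{x}\cdot\mathrm{R}\big(q\tau_{x}(x_{1}-y_{1})\big)b_{y}\ .
\]
Then $\|\Phi^{q}\|$ is at most a constant times
$\sum_{x}(1+|x|)J(x)\min\{1,q|x|\}$, which tends to $0$ by dominated
convergence. For $\vartheta_{1}$, take the lattice reflection composed with
the flip of all $\tau_{x}$. For $j>1$, take the plain reflection.

Each term with $x\neq y$ is bounded below by $-J(x-y)/4$. All these bounds
are attained in the product state in which $\tau_{x}=1$ and the spin $b_{x}$
points in the direction $\mathrm{R}(qx_{1}+\phi)e_{1}$. The average
$\omega^{q}$ of these states over $\phi$ is translation-invariant and
minimizes the energy density. It satisfies
$\omega^{q}(b_{x}\cdot b_{y})=\frac{1}{4}\cos(q(x_{1}-y_{1}))$ for $x\neq y$.
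So $\Gamma_{\omega^{q}}$ is the sum of atoms of mass $1/8$ at $\pm qe_{1}$
and of the uniform measure of mass $1/2$. Removing the uniform part, whose
mass on $\{|k|\leq q\}$ is $O(q^{d})$, leaves exactly $1/4$ on
$\{0<|k|\leq q\}$; it is to this atomic part of $\Gamma_{\omega^{q}}$ that
the stated equality refers, the full measure of the set being at least $1/4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Araki} H. Araki, On the equivalence of the KMS condition and the
variational principle for quantum lattice systems, \textit{Commun. Math.
Phys.} \textbf{38} (1974) 1--10.

\bibitem{AM} H. Araki and H. Moriya, Equilibrium statistical mechanics of
fermion lattice systems, \textit{Rev. Math. Phys.} \textbf{15} (2003)
93--198.

\bibitem{BP} J.-B. Bru and W. de Siqueira Pedra, Non-cooperative equilibria
of Fermi systems with long range interactions, \textit{Memoirs of the AMS}
\textbf{224}, no. 1052 (2013).

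\bibitem{BPY} J.-B. Bru, W. de Siqueira Pedra and R. S. Yamaguti Miada, On
the equivalence of the KMS condition and the variational principle for
quantum lattice systems with mean-field interactions, arXiv preprint (2021).

\bibitem{LP} J. L. Lebowitz and O. Penrose, Rigorous treatment of the van der
Waals--Maxwell theory of the liquid-vapor transition, \textit{J. Math. Phys.}
\textbf{7} (1966) 98--113.

\bibitem{Lieb} E. H. Lieb, Quantum-mechanical extension of the
Lebowitz--Penrose theorem on the van der Waals theory, \textit{J. Math.
Phys.} \textbf{7} (1966) 1016--1024.

\bibitem{BPR} J.-B. Bru, W. de Siqueira Pedra and K. Rodrigues Alves, From
short-range to mean-field models in quantum lattices, arXiv:2203.01021.

\bibitem{CP} M. Cassandro and E. Presutti, Phase transitions in Ising systems
with long but finite range interactions, \textit{Markov Process. Related
Fields} \textbf{2} (1996) 241--262.

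\bibitem{BZ} A. Bovier and M. Zahradn\'{\i}k, The low-temperature phase of
Kac--Ising models, \textit{J. Stat. Phys.} \textbf{87} (1997) 311--332.

\bibitem{LMP} J. L. Lebowitz, A. Mazel and E. Presutti, Liquid-vapor phase
transitions for systems with finite-range interactions, \textit{J. Stat.
Phys.} \textbf{94} (1999) 955--1025.

\bibitem{FSS} J. Fr\"{o}hlich, B. Simon and T. Spencer, Infrared bounds,
phase transitions and continuous symmetry breaking, \textit{Commun. Math.
Phys.} \textbf{50} (1976) 79--95.

\bibitem{DLS} F. J. Dyson, E. H. Lieb and B. Simon, Phase transitions in
quantum spin systems with isotropic and nonisotropic interactions,
\textit{J. Stat. Phys.} \textbf{18} (1978) 335--383.

\bibitem{FILS} J. Fr\"{o}hlich, R. Israel, E. H. Lieb and B. Simon, Phase
transitions and reflection positivity. I. General theory and long range
lattice models, \textit{Commun. Math. Phys.} \textbf{62} (1978) 1--34.

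\bibitem{BCC} M. Biskup, L. Chayes and N. Crawford, Mean-field driven
first-order phase transitions in systems with long-range interactions,
\textit{J. Stat. Phys.} \textbf{122} (2006) 1139--1193.

\bibitem{Koma} T. Koma, Nambu--Goldstone modes for superconducting lattice
fermions, arXiv:2201.13135.

\bibitem{Dyson} F. J. Dyson, Existence of a phase-transition in a
one-dimensional Ising ferromagnet, \textit{Commun. Math. Phys.} \textbf{12}
(1969) 91--107.

\bibitem{KP} H. Kunz and C.-E. Pfister, First order phase transition in the
plane rotator ferromagnetic model in two dimensions, \textit{Commun. Math.
Phys.} \textbf{46} (1976) 245--251.

\bibitem{GS} C. Garban and T. Spencer, Continuous symmetry breaking along the
Nishimori line, arXiv:2109.01617.

\bibitem{Balaban} T. Balaban, A low temperature expansion for classical
$N$-vector models. I. A renormalization group flow, \textit{Commun. Math.
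Phys.} \textbf{167} (1995) 103--154.

\bibitem{OA1} OpenAI, Spontaneous magnetization in the quantum Heisenberg
ferromagnet, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{OA2} OpenAI, Bose--Einstein condensation at positive temperature in
the dilute hard-sphere gas, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{Israel} R. B. Israel, Existence of phase transitions for long-range
interactions, \textit{Commun. Math. Phys.} \textbf{43} (1975) 59--68.

\bibitem{Araki1d} H. Araki, On uniqueness of KMS states of one-dimensional
quantum lattice systems, \textit{Commun. Math. Phys.} \textbf{44} (1975)
1--7.

\bibitem{Bog} N. N. Bogolyubov Jr., \textit{A Method for Studying Model
Hamiltonians}, Oxford: Pergamon Press, 1972.

\bibitem{Eldan} R. Eldan, Taming correlations through entropy-efficient
measure decompositions with applications to mean-field approximation,
\textit{Probab. Theory Relat. Fields} \textbf{176} (2020) 737--755.

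\bibitem{GR} L. Greengard and V. Rokhlin, A fast algorithm for particle
simulations, \textit{J. Comput. Phys.} \textbf{73} (1987) 325--348.

\bibitem{WW} E. T. Whittaker and G. N. Watson, \textit{A Course of Modern
Analysis}, 4th ed., Cambridge University Press, 1927.

\end{thebibliography}

\end{document}
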